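\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\lL}{\mathscr{L}}
\newcommand{\om}{\omega}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Map}{Map}

\begin{document}

\title[Symplectizations, periodic flows and Lagrangians]{Symplectomorphism groups of symplectizations, periodic Reeb flows, and a space of Lagrangian tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the weak homotopy type of the compactly supported symplectomorphism group of the symplectization of every closed contact $3$-manifold with a periodic Reeb flow, and of the standard $3$-torus. In each case it is the loop space of a compact group of contactomorphisms. For the $3$-torus we prove that the space of exact Lagrangian tori in $T^*T^2$ is weakly contractible. We also show that no such description holds in general: when there is an $S^1\times S^2$ summand, loops of contactomorphisms miss a free abelian group of infinite rank.
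\end{abstract}

\maketitle

\noindent{\bf MSC classes:} 53D35, 53D12, 57K43

\section{Introduction}

Holomorphic curves have determined the symplectomorphism groups of many $4$-manifolds which are closed or have convex ends, see \cite{Gromov}, \cite{AM}, \cite{Evans}, \cite{WendlF} and recently \cite{ABH}. Much less is known in the presence of a concave end. The basic example is the symplectization $sM=(M\times(0,\infty),d(r\alpha))$ of a closed connected contact $3$-manifold $(M,\ker\alpha)$.

There is one evident source of elements of $\Symp_c(sM)$. Take a based loop of contactomorphisms, with contact Hamiltonian $h_s$, and a function $\chi(r)$ equal to $0$ for small $r$ and to $1$ for large $r$. The time-one map of $\chi(r)rh_s$ has compact support. Writing $\lL$ for based loops, we get a map
\[
\tau:\lL\Cont(M)\longrightarrow\Symp_c(sM).
\]
If the Reeb flow is a circle action, $\tau$ sends it to the fibered Dehn twist.

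Hind, Pinsonnault and Wu \cite{HPW} proved that $\Symp_c(sL(n,1))\simeq\lL(U(2)/\ZZ_n)$. For their manifolds the Reeb flow is a free circle action whose quotient is a sphere. Our main result allows any circle action. We write $L(p,q)$ for the contact quotient of the standard $S^3$ by the group $\Gamma$ generated by $\mathrm{diag}(e^{2\pi i/p},e^{2\pi iq/p})$, and count $S^3=L(1,1)$ as a lens space.

\begin{theorem}\label{thm:main}
Let $M$ be a closed connected contact $3$-manifold admitting a contact form whose Reeb flow is a circle action. If $M$ is a lens space, then it is contactomorphic to some $L(p,q)$. Set
\[
K=\begin{cases}
U(2)/\Gamma&\text{if }M=L(p,1),\\
(U(1)\times U(1))/\Gamma&\text{if }M=L(p,q),\ q\not\equiv1\bmod p,\\
\text{the Reeb circle}&\text{if $M$ is not a lens space.}
\end{cases}
\]
Then $\tau:\lL K\to\Symp_c(sM)$ is a weak homotopy equivalence. In particular $\Symp_c(sM)\simeq\ZZ^2$ in the second case, and in the third case $\Symp_c(sM)\simeq\ZZ$ is generated by the fibered Dehn twist.
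\end{theorem}

The theorem covers all quotients of $S^3$ by finite subgroups of $U(2)$ acting freely, all prequantization bundles over surfaces, and the links of all weighted homogeneous normal surface singularities. It implies that $\pi_j(K)$ is a direct summand of $\pi_j(\Cont(M))$ for every $j\geq1$.

The first case is the theorem of \cite{HPW}, which rests on work of Coffey \cite{Coffey}. For free actions with a base of higher genus, closely related results on ruled surfaces are in \cite{Coffey} and \cite[Section 9]{HI}. Chen \cite{Chen} used orbifold curves to determine the smooth type of symplectic homology cobordisms between lens spaces. We work instead equivariantly on a smooth ruled surface. The comparison of symplectic forms through a common tame almost complex structure goes back to \cite{Gromov} and \cite{McDuffAC}. An explicit estimate, Lemma~\ref{lem:tame}, takes the place of inflation.

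The second part of the paper treats the unit cotangent bundle $T^3$ of $T^2$, which has no periodic Reeb flow.

\begin{theorem}\label{thm:torus}
The space of exact Lagrangian tori in $T^*T^2$ is weakly contractible. The map $\tau:\lL T^2\to\Symp_c(sT^3)$, where $T^2$ acts by translations, is a weak homotopy equivalence.
\end{theorem}

The first assertion is the strong nearby Lagrangian conjecture for $T^2$, in the terminology of \cite{CP}. Its analogue for $\RR P^2$ is in \cite{HPW}. Connectedness is due to Dimitroglou Rizell, Goodman and Ivrii \cite{DGI}, and we use both their theorem and their method of joining holomorphic planes into spheres. Gao, Wu and Yuan \cite{GWY}, in proving connectedness for the Klein bottle, observed that an area count removes the need for genericity from this method. The same count lets us work in families.

One might now expect $\tau$ to be a weak equivalence for every $M$, or at least for every Stein fillable one. In the third part we disprove this.

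\begin{theorem}\label{thm:exotic}
Let $M$ be the contact connected sum of the standard $S^1\times S^2$ with any closed connected contact $3$-manifold. There is a surjective homomorphism
\[
\Delta:\pi_0\Symp_c(sM)\longrightarrow\bigoplus_{k\geq1}\ZZ
\]
which vanishes on the image of $\pi_1\Cont(M)$ and depends only on the smooth isotopy class. Moreover,
\[
\Symp_c(s(S^1\times S^2))\simeq\ZZ\times\lL\Emb(S^1,S^1\times\RR^3),
\]
with loops based at the core circle.
\end{theorem}

The loops of circles and the invariants used here are versions of those of Dax \cite{Dax} and of Budney and Gabai \cite{BG}. Lin and Wu \cite{LW} used related diffeomorphisms to produce non-isotopic symplectic forms. In our setting the diffeomorphisms can themselves be made symplectic. We leave open whether $\tau$ is a weak equivalence for all tight irreducible $M$. In particular we do not treat virtually overtwisted lens spaces, and we do not compute $\Cont(M)$.

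\medskip
\noindent{\bf Conventions.} Compactly supported groups carry the direct limit of the $C^\infty$-topologies. Homotopy groups are computed with smooth families, and supports and neighborhoods are uniform in the parameter. Families over the ball $B^{k+1}$ are radially constant near its boundary $S^k$.

\section{Symplectomorphism Groups of $sM$ for Periodic Reeb Flows}\label{sec:periodic}

Rescale $\alpha$ so that its Reeb field $R$ generates an effective action of $S^1=\RR/2\pi\ZZ$. The quotient $O=M/S^1$ is a closed $2$-orbifold with area form $d\alpha$, so the Euler number of the action is nonzero.

\subsection{The group of strict contactomorphisms}

Let $\Aut(\alpha)$ be the group of diffeomorphisms preserving $\alpha$. It lies in the group $\Diff^{S^1}(M)$ of equivariant diffeomorphisms.

The invariant contact forms $\alpha'$ with $\alpha'(R)=1$ make up a convex set, because the $d\alpha'$ are area forms on $O$ with the same integral. Let $\alpha_s$ be the segment from $\alpha$ to $\alpha'$. The vector field $Y_s\in\ker\alpha_s$ defined by $\iota_{Y_s}d\alpha_s=-\dot\alpha_s$ generates an equivariant isotopy $\rho_s$ with $\rho_s^*\alpha_s=\alpha$. Thus the action determines $\alpha$ up to isotopy. Taking $\alpha'=g^*\alpha$, the paths $g\rho_s$ define a deformation retraction
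\begin{equation}\label{eq:gray}
\Diff^{S^1}(M)\longrightarrow\Aut(\alpha).
\end{equation}

\begin{prop}\label{prop:K}
The form $\alpha$ can be chosen so that $O$ is a good orbifold and $K\hookrightarrow\Aut(\alpha)$ induces isomorphisms on $\pi_j$ for all $j\geq1$.
\end{prop}

\begin{proof}
Suppose $M$ is a lens space. By the classification of its Seifert fibrations \cite{GL}, we have $M=S^3/\Gamma$ with $\Gamma$ diagonal, and the action is covered by a diagonal linear flow. After conjugating coordinates, both weights of this flow are positive. Then $\alpha_{\rm std}/\alpha_{\rm std}(R)$ belongs to the convex set above, so the contact structure is standard. We replace $\alpha$ by the round form. Now $O$ is a smooth sphere if $\Gamma$ is scalar, and a sphere with two cone points of equal order otherwise.

If $M$ is not a lens space, then $O$ is not a sphere with at most two cone points. So $O$ is good in all cases.

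Consider the fibration
\[
C^\infty(O,S^1)\longrightarrow\Diff^{S^1}(M)\longrightarrow\Diff(O)
\]
over the components of $\Diff(O)$ in the image. Its fiber is homotopy equivalent to $S^1\times H^1(|O|;\ZZ)$, where $|O|$ is the underlying surface. The identity component $\Diff_0(O)$ has the homotopy type of the corresponding group for $|O|$ with the cone points marked. By \cite{Smale} and \cite{EE}, this is $SO(3)$ and $S^1$ in the two lens space cases, $T^2$ for a smooth torus, and a point otherwise.

In the lens space cases, $K$ is an extension of this $SO(3)$ or $S^1$ by the Reeb circle. For a smooth torus, the boundary map $\pi_1(T^2)\to H^1(T^2;\ZZ)$ is contraction with the Euler class, and is injective. The proposition follows from the long exact sequence and \eqref{eq:gray}.
\end{proof}

\subsection{Reducing $sM$ to a ruled surface}

A closed good $2$-orbifold is a finite quotient of a surface \cite{Scott}, say $O=\Sigma/G$. Pulling back the Seifert fibration gives a principal circle bundle $P\to\Sigma$, on which $G$ acts freely with quotient $M$. The form $\alpha$ lifts to a $G$-invariant connection on $P$. Its curvature is an area form $\sigma$ on $\Sigma$, of total area $2\pi n$ with $n\geq1$.

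Let $\nu=P\times_{S^1}\CC$, and let $\pi:X=P\times_{S^1}(\CC\cup\infty)\to\Sigma$ be its compactification. Denote the fiber class by $F$, and the sections at $0$ and $\infty$ by $S_-$ and $S_+$. Then $S_\pm^2=\pm n$ and $X\setminus(S_-\cup S_+)=P\times\RR$, where $t\in\RR$ is the logarithm of the fiber norm. We split $TX=V\oplus H$ into the vertical part and the horizontal part given by $\alpha$.

Fix $0<a<b$. Call $f:\RR\to(a,b)$ \emph{admissible} if $f'>0$, and $f=a+c_-e^{2t}$ for $t\ll0$ and $f=b-c_+e^{-2t}$ for $t\gg0$, with constants $c_\pm>0$. Then
\[
\om_f=d(f(t)\alpha)=f'\,dt\wedge\alpha+f\,\pi^*\sigma
\]
extends to a symplectic form on $X$, whose class does not depend on $f$. Fix one such form $\om$. Its primitive $\lambda=f\alpha$ identifies the complement of the sections with $(P\times(a,b),d(r\alpha))$. Let $J_0$ be standard on $V$ and equal on $H$ to the lift of a $G$-invariant complex structure on $\Sigma$.

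We use three groups:
\begin{itemize}
\item $\mathcal H$, the $G$-equivariant symplectomorphisms of $(X,\om)$ preserving $S_-$ and $S_+$;
\item $\mathcal A\subset\mathcal H$, induced by the $G$-equivariant diffeomorphisms of $P$ preserving $\alpha$;
\item $\mathcal E\subset\mathcal H$, the elements equal to the identity near $S_-$ and to an element of $\mathcal A$ near $S_+$.
\end{itemize}
The group $\mathcal E$ is also the group of symplectomorphisms of $M\times(a,b)$ equal to the identity near $r=a$ and to an element of $\Aut(\alpha)$ near $r=b$. Indeed, such a map acts trivially on $\pi_1$. It therefore has a unique lift equal to the identity near $r=a$, and by uniqueness this lift commutes with $G$.

\begin{prop}\label{prop:E}
The group $\mathcal E$ is weakly contractible.
\end{prop}

\subsection{Holomorphic rulings}

Let $\mathcal J$ be the space of $G$-invariant $\om$-tame almost complex structures which equal $J_0$ at the points of $S_-$ and make $S_+$ holomorphic. The map $J\mapsto(J+J_0)^{-1}(J-J_0)$ identifies $\mathcal J$ with a convex set.

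\begin{lemma}\label{lem:ruling}
For $J\in\mathcal J$ there is a $G$-equivariant diffeomorphism $\Psi_J$ of $X$, depending smoothly on $J$, which is the identity on $S_-$, preserves $S_+$, and maps each fiber biholomorphically onto a $J$-holomorphic sphere. If $\phi\in\mathcal E$, then $\Psi_{\phi_*J_0}=\phi$.
\end{lemma}

\begin{proof}
We first show that $F$ has no nodal $J$-holomorphic representative. If $\Sigma$ has positive genus, every spherical class is a multiple of $F$, and this is clear. Let $\Sigma=S^2$. Each component of a nodal curve has a class $xS_-+yF$, where $y\geq0$ is its intersection number with $S_+$. If $y=0$, positivity of area gives $x>0$. The component then meets $S_-$ negatively, so it covers $S_-$. Since $F\cdot S_+=1$, we get $F=C+mS_-$ with $C$ a simple sphere and $m\geq1$. But
\[
C^2-c_1(C)+2=-nm(m+1)<0,
\]
which contradicts the adjunction inequality.

So the space of $J$-spheres in class $F$ is compact. By adjunction and automatic transversality, these spheres are embedded and are the fibers of a smooth fibration of $X$ which depends smoothly on $J$, see \cite{Gromov}, \cite{McDuff}, \cite{HLS}. Each meets each of $S_\pm$ once and transversely.

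Let $C_x$ be the sphere through $x\in S_-$. Define $\Psi_J$ on $\nu_x\cup\infty$ as the unique biholomorphism onto $C_x$ which sends $0$ to $x$, sends $\infty$ into $S_+$, and whose derivative at $0$ induces the identity of $\nu_x=T_xX/T_xS_-$. Equivariance and the last assertion follow from uniqueness.
\end{proof}

Call an almost complex structure on $X$ \emph{fibered} if the fibers and $S_\pm$ are holomorphic, and it induces the standard orientations on $V$ and $TX/V$. For example, $\Psi_J^*J$ is fibered.

\begin{lemma}\label{lem:tame}
Every compact family of fibered structures is tamed by a single form $\om_f$ with $f$ admissible.
\end{lemma}

\begin{proof}
For $w\in V$ and $v\in H$ write $J(w+v)=(j_Vw+Av)+j_Hv$, where $A:H\to V$. Since $S_\pm$ are horizontal and holomorphic, $A$ vanishes along them. In particular every $\om_f$ tames $J$ at the points of $S_\pm$.

Away from $S_\pm$, measure $H$ by a metric on $\Sigma$, and $V$ by the cylindrical metric $dt^2+\alpha^2$. The cylindrical norm is a smooth norm on $V$ multiplied by a factor comparable to the inverse distance to $S_-\cup S_+$. Hence there are $c,C>0$, uniform in the family, with
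\[
(dt\wedge\alpha)(w,j_Vw)\geq c|w|^2,\qquad\sigma(v,j_Hv)\geq c|v|^2,\qquad|Av|\leq C|v|.
\]
It follows that
\[
\om_f(w+v,J(w+v))\geq f'\big(c|w|^2-C|w||v|\big)+ac|v|^2.
\]
If $f'\leq ac^2/C^2$, the right side is at least $\frac c2(f'|w|^2+a|v|^2)$. Because $t$ ranges over all of $\RR$, there are admissible functions with arbitrarily small derivative.
\end{proof}

\begin{remark}\label{rem:product}
Both lemmas also hold on $S^2\times S^2$ with factors of equal area and $G$ trivial. There $\alpha$ is the flat connection, $f$ takes values in $(-1,1)$, and $\om_f=f'\,dt\wedge\alpha+\pi^*\sigma$. Nodal curves are excluded because $F$ has minimal area, and the estimate holds with $1$ in place of $a$.
\end{remark}

\subsection{$\Symp_c(sM)$ as a loop space}

\begin{proof}[Proof of Proposition~\ref{prop:E}]
Let $\phi_z$, $z\in S^k$, be a family in $\mathcal E$, with $k\geq0$.

\emph{Step 1: extension over the ball in $\mathcal H$.}
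Extend $J_z=\phi_{z*}J_0$ to a family in $\mathcal J$ over $B^{k+1}$, and put $\Psi_z=\Psi_{J_z}$. By Lemma~\ref{lem:tame}, one form $\om_{f_1}$ tames all the structures $\Psi_z^*J_z$. So do the forms
\[
\om_{z,s}=(1-s)\om_{f_1}+s\Psi_z^*\om,\qquad0\leq s\leq1.
\]
These are therefore symplectic on $X$ and on $S_\pm$. They are cohomologous, since $\Psi_z$ preserves the classes $F$ and $S_-$.

Lemma~\ref{lem:moser} gives equivariant diffeomorphisms $m_z$ preserving $S_\pm$, with $m_z^*\Psi_z^*\om=\om_{f_1}$. For $z\in S^k$ we have $\Psi_z=\phi_z$, so $\om_{z,s}$ does not depend on $z$. We may thus take $m_z$ to be a fixed map $m$ there. Then $\Phi_z=\Psi_zm_zm^{-1}$ lies in $\mathcal H$ and extends $\phi_z$.

\emph{Step 2: exactness.}
Let $\phi$ be an equivariant symplectomorphism preserving the sections, defined on $X$ or near one section. The closed form $\phi^*\lambda-\lambda$ has a class in $H^1(P;\RR)$, which equals $\pi^*H^1(\Sigma;\RR)$ because $n\neq0$. Call $\phi$ \emph{exact} if this class is zero. Elements of $\mathcal E$ and $\mathcal A$ are exact.

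In general, let $\beta$ be the harmonic form on $\Sigma$ representing the class, for a $G$-invariant metric. The vector field $Y$ with $\iota_Y\om=-\pi^*\beta$ is horizontal, so it is tangent to $S_\pm$. Precomposing $\phi$ with its time-one flow makes $\phi$ exact. This correction is smooth in $\phi$ and does not change exact maps. We apply it to the $\Phi_z$.

\emph{Step 3: straightening near the sections.}
Let $S$ be either section, and identify a neighborhood of $S$ with its normal bundle. We deform the germ of $\Phi_z$ along $S$ in three stages. Conjugation by fiber dilations deforms it to its normal derivative, a linear bundle automorphism. Polar decomposition deforms this to a unitary automorphism, that is, a $G\times S^1$-equivariant diffeomorphism of $P$. The retraction \eqref{eq:gray}, applied to $P$, deforms that to an element $g_z\in\mathcal A$. We obtain a path $\psi_{z,s}$ of equivariant germs from $\Phi_z$ to $g_z$, stationary for $z\in S^k$.

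Along $S$, each $\psi_{z,s}$ preserves the $\om$-orthogonal splitting $TS\oplus V$ and the orientations of both summands. The segment from $\om$ to $\psi_{z,s}^*\om$ thus consists of cohomologous symplectic forms near $S$, all positive on $S$. By Lemma~\ref{lem:moser} and Step 2 we may make all the $\psi_{z,s}$ symplectic and exact, without changing them for $z\in S^k$ or at the ends of the path.

The isotopy $\psi_{z,s}\Phi_z^{-1}$ is now generated by a vector field whose dual $1$-form is closed near $S$ and exact off $S$. Removing $S$ does not change $H^1$ of the neighborhood, so this form is exact near $S$. Normalize the Hamiltonian to have mean zero on $S$, cut it off by a $G$-invariant function, and compose $\Phi_z$ with its time-one map. The new $\Phi_z$ equals $g_z$ near $S$ and is unchanged for $z\in S^k$.

After doing this at both sections, $\Phi_z$ agrees near $S_\pm$ with elements $g_z^\pm\in\mathcal A$, and $g_z^-$ is the identity for $z\in S^k$. So $(g_z^-)^{-1}\Phi_z$ extends $\phi_z$ over the ball in $\mathcal E$.
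\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $\alpha$ as in Proposition~\ref{prop:K}, and $(a,b)$ containing the support of $\chi'$. Restriction to the end $r=b$ gives
\[
\Symp_c(M\times(a,b))\longrightarrow\mathcal E\longrightarrow\Aut(\alpha).
\]
This is a Serre fibration, because a path in $\Aut(\alpha)$ with contact Hamiltonian $h_s$ is lifted by the flow of $\chi(r)rh_s$. The same formula maps the path-loop fibration of $\Aut(\alpha)$ to this one, and restricts to $\tau$ on the fibers. Both total spaces are weakly contractible. Hence $\tau:\lL\Aut(\alpha)\to\Symp_c(M\times(a,b))$ is a weak equivalence. Now let $a\to0$ and $b\to\infty$, and apply Proposition~\ref{prop:K}.
\end{proof}

\section{Space of Lagrangian Tori in $T^*T^2$}

Use coordinates $(q,p)\in(\RR/2\pi\ZZ)^2\times\RR^2$, with $\lambda=p\,dq$ and $\om=d\lambda$. Let $L_0$ be the zero section and $\mathcal L$ the space of embedded exact Lagrangian tori. Every element of $\mathcal L$ is Hamiltonian isotopic to $L_0$ by \cite[Theorem B]{DGI}, so $\mathcal L$ is connected.

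Let $\widetilde{\mathcal L}$ be the space of exact Lagrangian embeddings $T^2\to T^*T^2$ homotopic to the zero section. It is a principal $\Diff_0(T^2)$-bundle over $\mathcal L$. The projection $\widetilde{\mathcal L}\to\Map_0(T^2,T^2)\simeq T^2$ is a weak equivalence on each fiber \cite{EE}, and so
\begin{equation}\label{eq:param}
\widetilde{\mathcal L}\simeq\mathcal L\times T^2.
\end{equation}

Compactify $T^2\times(-1,1)^2$ to $X=S^2\times S^2$ by adding the spheres $D_i^\pm=\{p_i=\pm1\}$, with union $D$. We regard $X$ as ruled over the second factor, as in Remark~\ref{rem:product}, with $L_0=\{t=0,\ p_2=0\}$. The $D_1^\pm$ are the sections $S_\pm$, the $D_2^\pm$ are fibers, and $J_0$ is a product of rotation invariant structures. For a compact surface $v$ with boundary in $X\setminus D$, Stokes' theorem gives
\begin{equation}\label{eq:area}
\int_v\om=\int_{\partial v}\lambda+2\pi\,v\cdot D.
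\end{equation}

Let $L_z$, $z\in S^k$, $k\geq1$, be a family in $\mathcal L$ with $L_{z_0}=L_0$. After scaling $p$, all $L_z$ lie in $X\setminus D$. By \eqref{eq:param} we can parametrize them, and so choose Weinstein coordinates $(q,p)$ near $L_z$ which vary smoothly with $z$ and are the given ones for $z=z_0$.

\subsection{Holomorphic planes}

Choose compatible structures $J_z$ on $X\setminus L_z$ which equal $J_0$ near $D$ and satisfy $J_z\partial_{q_i}=-|p|\partial_{p_i}$ in the Weinstein coordinates near $L_z$. For $z=z_0$ we arrange that $J_{z_0}\partial_{q_i}$ is a multiple of $\partial_{p_i}$ everywhere.

Write $p=e^s(\cos\vartheta,\sin\vartheta)$. Near $L_z$, the structure $J_z$ is cylindrical on a negative end modelled on the flat unit cotangent bundle $T^3$. The Reeb flow there is Morse--Bott and has no contractible orbits. Let $\gamma^\pm_\theta$ be the simple orbit $\{\cos\vartheta=\pm1,\ q_2=\theta\}$.

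\begin{lemma}\label{lem:planes}
For each $z$, $\theta$ and sign, there is a unique embedded $J_z$-holomorphic plane $u^\pm_{z,\theta}$ asymptotic to $\gamma^\pm_\theta$ which has intersection number $1$ with $D_1^\pm$ and misses the other components of $D$. These planes depend smoothly on $(z,\theta)$. For fixed $z$ they are disjoint and foliate two embedded hypersurfaces.
\end{lemma}

\begin{proof}
Let $\mathcal M^\pm$ be the space of triples $(z,\theta,u)$ with $u$ such a plane, up to parametrization. We show that $\mathcal M^\pm\to S^k\times S^1$ is a covering with one sheet.

\emph{Compactness.} By \eqref{eq:area} all the planes have area $2\pi$. By \cite{BEHWZ}, a sequence of them has a subsequence converging to a genus zero building with one unmatched negative puncture. Its top level lies in some $X\setminus L_z$ and its lower levels lie in $\RR\times T^3$.

Since $L_z$ is exact, \eqref{eq:area} shows that every nonconstant top component $v$ has $v\cdot D\geq1$. The total intersection number is $1$, so there is only one such $v$. The building is a tree. A branch at a puncture of $v$ which did not contain the unmatched puncture would contract a Reeb orbit in $T^3$, which is impossible. Hence $v$ is a plane. Its orbit is homotopic to the unmatched one, so the two have the same period. The lower levels then have zero contact area, and by stability there are none.

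A plane asymptotic to a simple orbit is embedded near its puncture. By the adjunction formula for punctured curves (\cite{Siefring}, and \cite[Section 4]{WendlA} in the Morse--Bott case), its number of singular points, counted with positive weights, is constant under deformation. So $v$ is embedded and $\mathcal M^\pm$ is compact.

\emph{Regularity.} The divisor $D$ is anticanonical and $L_z$ has zero Maslov class in $X\setminus D$. So $u$ has Maslov index $2$ and Fredholm index $1$, see \cite{DGI}. With the asymptotic orbit held fixed, the index is $0$. By \cite[Theorem 1]{WendlA}, an immersed curve of genus $g$ with $e$ even punctures is regular for such a constrained problem if its index exceeds $2g-2+e$. Here $2g-2+e\leq-1$. Hence $\mathcal M^\pm\to S^k\times S^1$ is a local diffeomorphism, and therefore a covering.

\emph{The degree.} Let $z=z_0$. A plane $u$ as above misses $D_2^\pm$, so $\int_udp_2\wedge dq_2=0$ by Stokes' theorem. The integrand is nonnegative, and vanishes only where $dp_2$ and $dq_2$ vanish on $u$. So $u$ is the hemisphere $\{\pm p_1>0,\ p_2=0,\ q_2=\theta\}$, and there is exactly one sheet.

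\emph{The foliation.} The intersection number of two planes with distinct orbits is constant under deformation, and is zero at $z_0$. By positivity of intersections the planes are disjoint. Likewise, the normal component of $\partial_\theta u^\pm_{z,\theta}$ solves a linear Cauchy--Riemann equation and tends to $\partial_{q_2}$ at the puncture. Its zeros count positively, and their total is constant in $(z,\theta)$. It has no zeros at $z_0$, so it never has any.
\end{proof}

\begin{lemma}\label{lem:spheres}
There is a smooth family $I_z$, $z\in S^k$, of compatible almost complex structures on $X$, equal to $J_0$ near $D$, with the following property. The torus $L_z$ lies in an embedded hypersurface foliated by a circle of $I_z$-holomorphic spheres in class $F$, and these spheres cut out a circle fibration of $L_z$.
\end{lemma}

\begin{proof}
We straighten the ends as in \cite[Proposition 5.16]{DGI}. Near its puncture, $u^\pm_{z,\theta}$ is the graph of a function $\eta^\pm_{z,\theta}(s,q_1)$ over the trivial half-cylinder on $\gamma^\pm_\theta$, with values in the coordinates $(\vartheta,q_2)$. The moduli space in Lemma~\ref{lem:planes} is a compact smooth family in exponentially weighted spaces. Thus $\eta$ and its first derivatives in $(s,q_1,\theta)$ tend to $0$ uniformly as $s\to-\infty$.

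Multiply $\eta$ by a fixed cutoff function of $s+T$, equal to $0$ for $s\leq-T$ and to $1$ for $s\geq1-T$. For large $T$ the new graphs are $C^1$-close to the trivial cylinders, and hence symplectic. For fixed $(s,q_1)$ their $q_2$-coordinate is still a diffeomorphism as a function of $\theta$, so they still foliate two disjoint embedded hypersurfaces.

Near $L_z$ the two planes with parameter $\theta$ now coincide with the two halves of $\{p_2=0,\ q_2=\theta\}$. They join along a circle in $L_z$ to form a smooth symplectic sphere. Its intersections with $D$ show that its class is $F$.

The tangent planes of these spheres form a symplectic subbundle of $TX$ along the hypersurface that they foliate. It is $J_0$-invariant near $D$. Choose $I_z$ compatible on this subbundle and on its symplectic orthogonal, and extend over $X$.
\end{proof}

\subsection{Contracting the family}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
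Extend $I_z$ over $B^{k+1}$ through compatible structures equal to $J_0$ along $D$. Let $\Psi_{I_z}$ be as in Lemma~\ref{lem:ruling} and Remark~\ref{rem:product}. It preserves each component of $D$, since the $D_2^\pm$ are $I_z$-spheres in class $F$.

Let $\mathcal C$ be the space of essential embedded circles in the open annulus, which is contractible \cite{Gramain}. Call a torus in $X\setminus D$ \emph{fibered} if $\pi$ makes it a circle bundle over an element of $\mathcal C$, with fibers in $\mathcal C$. The space of fibered tori is a bundle over $\mathcal C$ with fiber $C^\infty(S^1,\mathcal C)$, so it is weakly contractible.

For $z\in S^k$ the torus $\Psi_{I_z}^{-1}(L_z)$ is fibered, by Lemma~\ref{lem:spheres}. Here the circles are essential because $L_z\to X\setminus D$ is a homotopy equivalence. Contract this family to $L_0$ and apply isotopy extension. We get diffeomorphisms $h_z$, $z\in B^{k+1}$, isotopic to the identity through maps that send fibers to fibers and preserve each component of $D$, such that
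\[
\Psi_z:=\Psi_{I_z}\circ h_z\quad\text{satisfies}\quad\Psi_z(L_0)=L_z\quad\text{for }z\in S^k.
\]

The structures $\Psi_z^*I_z$ are fibered. By Lemma~\ref{lem:tame} they are tamed by one form $\om_{f_1}$, and after translating $f_1$ we may assume $f_1(0)=0$. So the forms $\om_{z,s}=(1-s)\om_{f_1}+s\Psi_z^*\om$ are symplectic and cohomologous. For each of them, the components of $D$ are symplectic and meet orthogonally.

For $z\in S^k$ these forms vanish on $L_0$. They also have the same class in $H^2(X,L_0;\RR)$. Indeed, by \eqref{eq:area} they give area $2\pi$ to each of the four standard hemispheres with boundary on $L_0$, and these span $H_2(X,L_0;\RR)$.

Lemma~\ref{lem:moser} now gives diffeomorphisms $m_z$, preserving each component of $D$, with $(\Psi_zm_z)^*\om=\om_{f_1}$ and with $m_z(L_0)=L_0$ for $z\in S^k$. The tori $\Psi_zm_z(L_0)$, $z\in B^{k+1}$, are Lagrangian and lie in $X\setminus D$. They are exact, by \eqref{eq:area} applied to the images of the hemispheres. They extend $L_z$ over the ball, so $\mathcal L$ is weakly contractible.

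It remains to compute $\Symp_c(sT^3)$, where $sT^3=T^*T^2\setminus L_0$. By \eqref{eq:param}, the translations give a weak equivalence $T^2\to\widetilde{\mathcal L}$. The group $\Symp_c(T^*T^2)$ is contractible \cite{WendlF}, and its orbit map to $\widetilde{\mathcal L}$ is a fibration by Hamiltonian isotopy extension. The fiber consists of the maps fixing $L_0$ pointwise.

Conjugation by $p\mapsto\epsilon p$, with $\epsilon\to0$, contracts the germs of these maps along $L_0$ to the identity. The resulting isotopies of germs fix $L_0$, so they are Hamiltonian and can be cut off. The fiber is thus weakly equivalent to $\Symp_c(sT^3)$, and $\Symp_c(sT^3)\simeq\lL T^2$.

Finally, the loop of translations in $q_i$ is lifted by the flow of $(1-\chi(|p|))p_i$. Its time-$2\pi$ map is inverse to that of $\chi(|p|)p_i$. So the connecting map agrees with $\tau$ up to sign.
\end{proof}

\section{Symplectizations with an $S^1\times S^2$ Summand}\label{sec:exotic}

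Let $W=(\RR/\ZZ)\times\RR\times\CC$, with coordinates $(q,p,w)$ and Liouville form $\lambda=p\,dq+\frac12\mathrm{Im}(\bar w\,dw)$. Let $\gamma(x)=(x,0,0)$ be the core circle. The standard $S^1\times S^2$ is $M_0=\{p^2+|w|^2=1\}$. The map $(q,p,w;r)\mapsto(q,rp,\sqrt r\,w)$ identifies $sM_0$ with $W\setminus\gamma$, and each level $M_0\times\{r\}$ with the product of $S^1$ and an ellipsoid.

\subsection{$\Symp_c(sM_0)$ as a loop space}

The \emph{action} of an embedded circle $\kappa:S^1\to W$ is $\int\kappa^*\lambda$. A \emph{framing} is a symplectic frame of $TW$ along $\kappa$ whose first vector is $\kappa'$. Let $\Emb^{\rm fr}$ be the space of framed circles of action zero. The group $\Symp_c(W)$ acts on it, since $H^1_c(W;\RR)=0$.

By Lemma~\ref{lem:circle}, the orbit map through $\gamma$ is a fibration whose fiber is weakly equivalent to $\Symp_c(W\setminus\gamma)$. The group $\Symp_c(W)$ is weakly contractible \cite{Evans}. Hence $\Symp_c(sM_0)\simeq\lL\Emb^{\rm fr}$.

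Translation in $p$ shows that the condition on the action does not affect the homotopy type of the component of $\gamma$. As $SU(2)$ acts simply transitively on $S^3$, every circle has a canonical framing. The stabilizer of a nonzero vector in $Sp(4,\RR)$ is homotopy equivalent to $S^1$. Therefore
\[
\lL\Emb^{\rm fr}\simeq\lL\Map(S^1,S^1)\times\lL\Emb(S^1,W)\simeq\ZZ\times\lL\Emb(S^1,W).
\]
This is the last assertion of Theorem~\ref{thm:exotic}.

\subsection{The invariant $\Delta$}

Call a circle \emph{straight} if it has the form $x\mapsto(x,p,w)$ with $p$ and $w$ constant. Let $\kappa_s$, $s\in[0,1]$, be a path of embedded circles with straight endpoints. Lift it to maps $\tilde\kappa_s:\RR\to\RR^4$ with $\tilde\kappa_s(x+1)=\tilde\kappa_s(x)+e$, where $e=\partial_q$. For $k\geq1$ put
\[
G_k(s,x,y)=\tilde\kappa_s(x+y)-\tilde\kappa_s(x)+ke,\qquad x\in\RR/\ZZ,\quad y\in[0,1].
\]
This is a positive multiple of $e$ when $s$ or $y$ is $0$ or $1$. Elsewhere it is nonzero because $\kappa_s$ is injective. So $G_k/|G_k|$ defines a map $T^3\to S^3$, and we let $\Delta_k(\kappa)$ be its degree.

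The degree is invariant under homotopies of such paths, and is additive under concatenation. It vanishes for large $k$, since $G_k$ then has positive $e$-component.

\begin{lemma}\label{lem:level}
Suppose that each $\kappa_s$ lies in a level $M_0\times\{r(s)\}$, and that $\kappa_0$ and $\kappa_1$ lie in $\{p>0,\ w=0\}$. Then $\Delta_k(\kappa)=0$ for all $k$.
\end{lemma}

\begin{proof}
Let $N(s,x)\in e^\perp$ be the outward unit normal to the ellipsoid at $\kappa_s(x)$. It equals $\partial_p$ for $s=0,1$, so it defines a map $T^3\to S^3$. By convexity $\langle G_k,N\rangle\leq0$. Hence $G_k/|G_k|$ never equals $N$, and is homotopic to $-N$. This map misses $e$ and so has degree zero.
\end{proof}

Now let $M=M_0\#M'$. The sum is formed in a small Darboux ball $U\subset M_0$ around a point $b=(q_0,-1,0)$, and we keep the contact form on $M_0\setminus U$. Let $c=\{p=1,\ w=0\}\subset M_0\setminus U$. Let $\widehat M$ be the cover of $M$ corresponding to $\langle c\rangle\subset\pi_1(M)=\langle c\rangle*\pi_1(M')$. It is the union of a copy of $M_0\setminus U$ and a simply connected manifold $Q$ bounded by one sphere.

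By geometrization \cite{MT}, the universal cover of $M$ is a connected sum, along a tree, of copies of $S^3$, $\RR^3$ and $S^2\times\RR$. It therefore embeds in $S^3$. The manifold $Q$ lifts to this cover, so by Alexander's theorem $Q$ embeds in a ball with $\partial Q$ going to the boundary. We may thus fix an embedding $\widehat M\subset M_0$ which is the identity on $M_0\setminus U$.

For $\phi\in\Diff_c(M\times(0,\infty))$, lift the path of circles $r\mapsto\phi(c\times\{r\})$ to
\[
\widehat M\times(0,\infty)\subset W\setminus\gamma,
\]
starting from the copy of $c$ in $M_0\setminus U$. The track of a base point of $c$ gives an element of $\pi_1(M)$ which commutes with $c$, and is hence a power of $c$. So the lift ends at the same copy of $c$, and its circles are straight for small and for large $r$. Define $\Delta(\phi)=(\Delta_k)_{k\geq1}$ using this path.

Clearly $\Delta(\phi)$ depends only on the compactly supported smooth isotopy class of $\phi$. Conjugating by rescalings of $r$, we can isotope any two diffeomorphisms to have supports over disjoint intervals. Their product then gives the concatenated path. So $\Delta$ is a homomorphism.

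\begin{proof}[Proof of Theorem~\ref{thm:exotic}]
A loop $g_s$ of contactomorphisms lifts to $sM$ as $(x,r)\mapsto(g_s(x),re^{-u_s(x)})$ for some functions $u_s$. The smooth isotopy class of $\tau(g)$ depends only on the homotopy class of this loop of germs at $r=\infty$, among smooth maps of the same form. Deforming $u_s$ to zero shows that $\tau(g)$ is smoothly isotopic to a level preserving diffeomorphism. By Lemma~\ref{lem:level}, $\Delta(\tau(g))=0$.

For surjectivity, fix $m\geq1$. Choose an arc $I\subset S^1$ with $q_0$ in its interior, and points $x_1<x_2<x_1+1$ whose images lie outside $I$. Push a thin finger out of $\gamma$ at $\gamma(x_2)$, through the region $\{w\neq0\}$, until its tip is near $\gamma(x_1)$. Let it wind so that, in the universal cover, the tip is near $\tilde\gamma(x_1)-me$. Sweep the tip once over a small $2$-sphere linking $\gamma$ at $\gamma(x_1)$, and retract the finger. This gives a loop $\kappa_s$ of embedded circles based at $\gamma$.

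Filling in the linking sphere extends the loop to a disc of immersed circles with exactly one double point, which is transverse. Over this disc, $G_m$ has one transverse zero and the other $G_k$, $k\geq1$, have none. Hence $\Delta_k(\kappa)=\pm\delta_{km}$.

The moving part of $\kappa_s$ avoids the strip $\{q\in I,\ w=0\}$. We can therefore make the action of every $\kappa_s$ zero by adding a bump to its $p$-coordinate on a subarc of $I\setminus\{q_0\}$. The circles remain embedded, and their moving part avoids the closed ray $\ell=\{q=q_0,\ p\leq0,\ w=0\}$.

By Lemma~\ref{lem:circle} there is a Hamiltonian isotopy $\phi_s$, compactly supported in $W\setminus\ell$, with $\phi_s\circ\gamma=\kappa_s$. The derivative of $\phi_1$ along $\gamma$ is a loop in the stabilizer of $\partial_q$ in $Sp(4,\RR)$. It is contractible in $Sp(4,\RR)$, and hence in the stabilizer, because the inclusion is an isomorphism on $\pi_1$. Using Lemma~\ref{lem:circle} again, we continue the isotopy, fixing $\gamma$ and avoiding $\ell$, until its endpoint $\phi$ is the identity near $\gamma$. Thus $\phi\in\Symp_c(s(M_0\setminus\{b\}))$.

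Consider the square of embedded circles $\phi_s(\{p=r,\ w=0\})$, where $r$ runs from $0$ to a large value. Two of its sides consist of straight circles. The other two are the loop $\kappa$ and the path defining $\Delta(\phi)$ in $sM_0$. So $\Delta_k(\phi)=\pm\delta_{km}$.

Finally, conjugate $\phi$ by the lift of a contact isotopy which shrinks $U$ towards $b$. This does not change $\Delta(\phi)$, and moves the support into $s(M_0\setminus\overline U)$. The result extends by the identity to $sM$, with the same value of $\Delta$. As $m$ was arbitrary, $\Delta$ is onto.
\end{proof}

\appendix
\section{Two Forms of Moser's Argument}

We prove the two standard statements used above.

\begin{lemma}\label{lem:moser}
Let $\om_s$ be a path of cohomologous symplectic forms on a closed $4$-manifold $X$. Let $D$ be a union of embedded closed surfaces which, for every $s$, are symplectic and meet only in $\om_s$-orthogonal double points. Then there are vector fields $Y_s$, tangent to each component of $D$, whose flow $m_s$ satisfies $m_s^*\om_s=\om_0$.

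If $L\subset X\setminus D$ is a closed surface, Lagrangian for all $\om_s$, and $[\om_s]\in H^2(X,L;\RR)$ is constant, then $Y_s$ can also be taken tangent to $L$. The $Y_s$ can be chosen invariant under a finite symmetry group, smooth in auxiliary parameters, and equal to a given choice over the boundary of the parameter space. The same holds for germs along a smooth $D$.
\end{lemma}

\begin{proof}
We must solve $d\iota_{Y_s}\om_s=-\dot\om_s$. Choose a primitive $\beta_s$ of $-\dot\om_s$ whose pullback to $L$ vanishes, if $L$ is given. Near each double point take coordinates $(\zeta_1,\zeta_2)$ in which the branches are the coordinate planes, and change $\beta_s$ by an exact form so that it is the radial primitive there. Let $Y_s^0$ be the dual vector field. It is tangent to $L$. At a double point it vanishes, and its linearization is block diagonal because $\om_s$ and $\dot\om_s$ are.

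For each component $D_i$, choose a function $h_i$ vanishing on $D_i$ and supported near it, whose Hamiltonian vector field cancels the normal component of $Y_s^0$ along $D_i$. Near a double point, with $D_i=\{\zeta_2=0\}$, we can take $h_i=\langle\zeta_2,a(\zeta_1)\rangle$ with $a=O(|\zeta_1|^2)$. Then $dh_i$ vanishes along the other branch. Adding all these Hamiltonian fields to $Y_s^0$ gives $Y_s$.

The construction is smooth in parameters. The conditions on $Y_s$ are affine, so averaging and partitions of unity give the remaining assertions.
\end{proof}

\begin{lemma}\label{lem:circle}
Let $W$ and $\gamma$ be as in Section~\ref{sec:exotic}.
\begin{enumerate}
\item Every path of embedded circles of action zero, framed or not, is induced by a compactly supported Hamiltonian isotopy.
\item An element of $\Symp_c(W)$ with the same $1$-jet along $\gamma$ as the identity is Hamiltonian isotopic, through such elements, to one equal to the identity near $\gamma$.
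\end{enumerate}
Both statements hold with parameters. The Hamiltonians can be supported arbitrarily close to the circles. They can be taken to vanish near an arc around which the path is stationary, respectively around which the map is already the identity.
\end{lemma}

\begin{proof}
(1) The form $\om(\dot\kappa_s,\cdot)$ along $\kappa_s$ has zero period, because the action is constant. It is therefore the differential of a function at the points of the circle, and this function induces the path of circles. The remaining change of framing fixes the tangent vector. It is generated by quadratic forms on the normal spaces, and so by Hamiltonians vanishing to second order along the circle.

(2) Interpolate linearly between the germ of the map along $\gamma$ and the identity. The resulting germs $\psi_s$ satisfy $\psi_s^*\om=\om$ at the points of $\gamma$. The primitive of $\psi_s^*\om-\om$ given by radial contraction in $(p,w)$ vanishes to second order along $\gamma$. It vanishes identically near any arc around which $\psi_s$ is symplectic. Moser's argument with this primitive makes the $\psi_s$ symplectic, without changing their $1$-jets or the ends of the path. This isotopy of germs fixes $\gamma$ pointwise, so it has a Hamiltonian vanishing on $\gamma$, which we cut off.
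\end{proof}

\end{document}
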